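\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\F}{\mathrm{F}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}

\title[A proof of the cross-product conjecture]{A proof of the cross-product conjecture\\ for the number of linear extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the \emph{cross-product conjecture} of Brightwell, Felsner and Trotter:
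$\F(k+1,\ell)\,\F(k,\ell+1)\ge \F(k,\ell)\,\F(k+1,\ell+1)$ for all finite posets and all $k,\ell\ge1$.
Here $\F(k,\ell)$ counts the linear extensions in which three given elements appear in order, with gaps $k$ and~$\ell$.
Chan, Pak and Panova obtained this inequality with a factor $\frac12+\varepsilon$ on the right, where $\varepsilon$ depends on the poset.
Our proof uses couplings, network flows and matrix scaling on the lattice of order ideals.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

The subject of this paper is the \emph{cross-product conjecture}, which arose in the work of Brightwell, Felsner and Trotter on the $\frac13$--$\frac23$ Conjecture \cite{BFT}, see also~\cite{FT}. We prove it for all finite posets.

Let $P=(X,\prec)$ be a poset with $n$ elements. Its \emph{linear extensions} are the order-preserving bijections $L:X\to\{1,\dots,n\}$. Given distinct elements $x,y,z\in X$ and integers $k,\ell\ge 1$, we write $\cF(k,\ell)$ for the set of linear extensions with
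\[
L(y)-L(x)=k\qquad\text{and}\qquad L(z)-L(y)=\ell,
\]
and we put $\F(k,\ell):=|\cF(k,\ell)|$.

\begin{conj}[Cross-product conjecture {\cite[Conj.~3.1]{BFT}}]\label{conj:CPC}
For all $k,\ell\ge1$,
\begin{equation}\label{eq:CPC}\tag{CPC}
\F(k+1,\ell)\,\F(k,\ell+1)\ \ge\ \F(k,\ell)\,\F(k+1,\ell+1).
\end{equation}
\end{conj}

The case $k=\ell=1$ is \cite[Thm~3.2]{BFT}, and the case of width two is \cite[Thm~1.4]{CPP1}. For general posets, the main theorem of Chan, Pak and Panova \cite[Thm~1.2]{CPP2} gives \eqref{eq:CPC} with the right side multiplied by
\[
\frac12+\frac1{4n\sqrt{k\ell}}\,,\qquad \frac12+\frac1{16nk\ell^2}\qquad\text{or}\qquad\frac12+\frac1{16nk^2\ell}\,.
\]
The factor depends on which of $\F(k+2,\ell)$ and $\F(k,\ell+2)$ are nonzero, and when both vanish they obtain \eqref{eq:CPC} itself. The general conjecture is listed as open in \cite[\S2.2]{ACPP}. Recently, Virtanen \cite{Vir} proved one of its consequences, an inequality for the position of a single element conjectured in \cite[Conj.~10.4]{CP}.

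\begin{thm}[Main theorem]\label{t:main}
The inequality \eqref{eq:CPC} holds for every finite poset $P=(X,\prec)$, all distinct $x,y,z\in X$, and all $k,\ell\ge1$.
\end{thm}

The factor $1$ is the best possible. Indeed, if $y$ is comparable to all other elements, then $\F(k,\ell)$ is a function of $k$ times a function of $\ell$, and \eqref{eq:CPC} is an equality. We prove the theorem in the following form.

\begin{thm}\label{t:general}
For all $1\le k\le p$ and $1\le \ell\le q$, we have
\begin{equation}\label{eq:general}
\F(p,\ell)\,\F(k,q)\ \ge\ \F(k,\ell)\,\F(p,q).
\end{equation}
\end{thm}

This is the \emph{generalized cross-product conjecture} \cite[Conj.~3.2]{CPP1} for positive gaps. The restriction cannot be dropped: the counterexamples in \cite[\S7.2]{CPP2} show that \eqref{eq:general} fails when $k$ and $p$ may be negative.

The proof does not use mixed volumes. Splitting a linear extension at $y$ gives
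\[
\F(k+i,\ell+j)\ =\ \sum_I a_i(I)\,b_j(I),
\]
where $I$ is the set of elements that precede~$y$. For $k=\ell=1$ one can apply the Ahlswede--Daykin inequality \cite{AD}, as was done in~\cite{BFT}. For general $k$ and $\ell$, we have the hypothesis of that inequality only for pairs of sets that differ by at most one element in each direction. We show that this local information is enough, provided that the laws of $I$ for the gaps $k$ and $k+1$ can be coupled so that $I$ acquires at most one new element. We then construct such a coupling by applying the same tools at~$x$.

\subsection*{Paper structure}
Section~\ref{s:local} establishes the local inequalities. In Section~\ref{s:flows} we use them to locate minimum cuts in a network on the lattice of ideals. In Section~\ref{s:cross} we compare the cuts of two such networks, which yields a coupling and a criterion for a cross product inequality. These are combined in Section~\ref{s:proof} to prove Theorems~\ref{t:main} and~\ref{t:general}. Section~\ref{s:finrem} contains final remarks.

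\section{Linear extensions with prescribed values}\label{s:local}

\subsection{Definitions and notation}
All posets are finite, and subsets carry the induced order. We write $S+u$ and $S-u$ for adding and removing an element. An \emph{ideal} is a lower order ideal. For ideals $K$ and $I$, we write $K\lessdot I$ if $I=K+u$ for some $u\notin K$, and we say that $I$ \emph{covers}~$K$. We write
\[
K\sqsubseteq I\qquad\text{if}\qquad K=I\ \text{ or }\ K\lessdot I.
\]
An element is \emph{isolated} in a poset if it is incomparable to all other elements. A function $Z$ on a finite set is extended to subsets by $Z(\cS):=\sum_{I\in\cS}Z(I)$.

\subsection{Schedules}
Fix a poset $R$ and weakly order-preserving maps $r,d:R\to\mathbb Z\cup\{\pm\infty\}$. Let $S\subseteq R$, and let $T=[t,t']$ be an interval of $|S|$ integers. The \emph{window} of an element $e$ is $[r(e),d(e)]\cap T$. A \emph{schedule} of $S$ on $T$ is an order-preserving bijection $S\to T$ that sends each element into its window. Let $A(S)$ and $B(S)$ be the sets of elements that come first and last, respectively, in some schedule of $S$ on~$T$.

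Suppose that $S$ and $S'=S-u+v$ both have schedules on $T$, where $u\in S$ and $v\notin S$. We call $S'$ a \emph{$(u,v)$-shift} of $S$ if
\[
u\text{ is minimal in }S+v,\qquad v\text{ is maximal in }S+v,\qquad r(u)\le t,\qquad d(v)\ge t'.
\]
Reversing the order of $R$ and of $T$ interchanges the roles of $(S,u)$ and $(S',v)$. We refer to this as duality.

\begin{lemma}\label{l:Hall}
\textup{(a)} If $m\in A(S)$ and $w\in B(S)$ are distinct, then some schedule of $S$ starts with $m$ and ends with~$w$.

\textup{(b)} If $S'$ is a $(u,v)$-shift of $S$, then $A(S)-u\subseteq A(S')$ and $B(S')-v\subseteq B(S)$.
\end{lemma}

\begin{proof}
We use two standard facts. First, by Hall's theorem, a family of $|T|$ nonempty subintervals of $T$ has distinct representatives if and only if every proper subinterval $T'\subset T$ contains at most $|T'|$ of its members.

Second, any bijection $L:S\to T$ that respects the windows can be turned into a schedule by repeatedly swapping the values of a pair $e\prec f$ with $L(e)>L(f)$. A swap respects the windows because $r$ and $d$ are monotone. It increases $\sum_e L_0(e)L(e)$, where $L_0$ is a fixed linear extension of $S$, so the process stops. A minimal element at $t$ and a maximal element at $t'$ are never moved.

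For (a), shrink the window of $m$ to $\{t\}$ and the window of $w$ to $\{t'\}$. By assumption, Hall's condition holds after either change alone. A proper subinterval $T'$ misses $t$ or $t'$, so the number of windows it contains is unaffected by one of the two changes. Thus Hall's condition holds after both, and (a) follows.

For (b), let $m\in A(S)-u$. Then $m$ is minimal in $S'$, because $v$ is maximal. Shrink the window of $m$ to $\{t\}$. If $T'$ misses $t$, this does not affect Hall's condition for $S'$ at~$T'$. If $T'$ misses $t'$, then it does not contain the window of $v$, and the condition for $S'$ follows from the condition for $S$ with the same change. Hence $m\in A(S')$. The other inclusion is dual.
\end{proof}

\begin{lemma}\label{l:shift}
Let $S'$ be a $(u,v)$-shift of $S$, and consider uniformly random schedules of $S$ and~$S'$. Their first elements $m,m'$ can be coupled so that $m=m'$ or $m=u$. Their last elements $w,w'$ can be coupled so that $w=w'$ or $w'=v$.
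\end{lemma}

\begin{proof}
Call a pair in $A(S)\times A(S')$ or in $B(S)\times B(S')$ \emph{good} if it satisfies the corresponding condition. We use induction on $|S|$. The case $|S|=1$ is clear, so let $|S|\ge2$.

Condition on a good pair $(m,m')$ of first elements. What remains is a pair of uniform schedules of $S-m$ and $S'-m'$ on $[t+1,t']$. If $m=m'$, the second set is a $(u,v)$-shift of the first. If $m=u$ and $m'\ne v$, it is an $(m',v)$-shift of the first. If $m=u$ and $m'=v$, the sets are equal. By induction, in each case the last elements can be sampled from their conditional laws so that they form a good pair. Dually, given a good pair of last elements, we can sample a good pair of first elements. In particular, it is enough to construct one of the two couplings.

Let $G(S)$ be the bipartite graph on $A(S)\sqcup B(S)$ that joins the first and the last element of every schedule. It has no isolated vertices, and by Lemma~\ref{l:Hall}(a) it joins all pairs of distinct elements. If one side has size $1$, it is a star. If one side has size at least $3$, any two vertices on the other side have a common neighbor. If the sides are different sets of size $2$, at most one edge is missing. Thus $G(S)$ is connected unless $A(S)=B(S)$ has size~$2$.

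Suppose that $G(S')$ is connected. Sample $m$ from the law of the first element of~$S$. If $m\neq u$, put $m':=m$, as Lemma~\ref{l:Hall}(b) allows. Otherwise choose any $m'\in A(S')$. Now resample the last and the first elements alternately, keeping the pairs good. The law of $m$ never changes. The successive values of $m'$ form a Markov chain on $A(S')$ which is irreducible and has positive holding probabilities. Its stationary law is the law of the first element of~$S'$. Hence any limit point of the laws of $(m,m')$ is the required coupling. The case when $G(S)$ is connected is dual.

Finally, suppose that neither graph is connected. Then exchanging the first and the last element of a schedule gives another schedule. Thus $m$ and $m'$ are uniform on the two-element sets $A(S)$ and $A(S')$, and the coupling exists by Lemma~\ref{l:Hall}(b).
\end{proof}

\subsection{Local inequalities}\label{ss:h}
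Let $Q$ be a poset with distinct \emph{marked} elements $z_1,\dots,z_s$, and fix integers $0=c_1<\dots<c_s$. We allow $s=0$. For an ideal $I$ of $Q$ and $j\ge1$, let $h_j(I)$ be the number of linear extensions $L$ of $Q\setminus I$ with $L(z_i)=j+c_i$ for all~$i$. If $I$ contains a marked element, we set $h_j(I):=0$. Removing the first element gives
\begin{equation}\label{eq:h1}
h_{j+1}(I)\ =\ \sum_{J\gtrdot I}h_j(J)\qquad\text{for all } I\ne Q.
\end{equation}

\begin{prop}\label{p:local}
Let $K\lessdot I$ be ideals of $Q$, and let $j\ge1$. For every ideal $K+m\ne I$ that covers $K$, we have
\begin{equation}\label{eq:h2}
h_j(K+m)\,h_{j+1}(I)\ \le\ h_j(I+m)\,h_{j+1}(K).
\end{equation}
Moreover,
\begin{equation}\label{eq:h3}
h_j(K)\,h_{j+1}(I)\ \le\ h_j(I)\,h_{j+1}(K).
\end{equation}
\end{prop}

\begin{proof}
Write $I=K+u$. For \eqref{eq:h2}, we may assume that the left side is positive. Then $I$ contains no marked element, and $h_{j+1}(K)>0$ by \eqref{eq:h1}. Let $R$ be $Q$ with a new greatest element~$v$, and put
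\[
r(e):=\sup\{j+1+c_i\,:\,z_i\preceq e\},\qquad d(e):=\inf\{j+1+c_i\,:\,z_i\succeq e\}.
\]
Then $r(u)=-\infty$ and $d(v)=+\infty$. The sets $S:=Q\setminus K$ and $S':=S-u+v$ have $h_{j+1}(K)$ and $h_{j+1}(I)$ schedules on $[1,|S|]$, respectively, and $S'$ is a $(u,v)$-shift of~$S$. By Lemma~\ref{l:shift}, the element $m\ne u$ is at least as likely to come first in $S'$ as in~$S$. This is \eqref{eq:h2}.

For \eqref{eq:h3}, place a chain of $N$ new elements above $Q$, and then add an isolated element~$m$. Let $h^*_j$ be the counts for this poset. For every ideal $H$ of $Q$, we have
\[
h_j^*(H+m)=h_j(H)\qquad\text{and}\qquad h^*_{j+1}(H)=N\,h_{j+1}(H)+O(1),
\]
where the error term counts extensions in which $m$ precedes the whole chain. Apply \eqref{eq:h2} to $h^*$, divide by $N$, and let $N\to\infty$.
\end{proof}

\begin{lemma}\label{l:support}
Let $s\ge1$. Suppose that $h_j(I)>0$, and that $Q\setminus I$ has more than $j+c_s$ unmarked isolated elements. Then $h_{j+1}(I)>0$, and $h_j(I+u)>0$ for every ideal $I+u\gtrdot I$ with $u$ unmarked.
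\end{lemma}

\begin{proof}
In an extension counted by $h_j(I)$, some isolated element $e$ comes after~$z_s$. Moving $e$ to the front proves the first claim. For the second, delete $u$ if it comes after $z_s$. Otherwise delete $u$ and move $e$ into its place.
\end{proof}

\section{Flows on the lattice of ideals}\label{s:flows}

\subsection{Left and right pairs}\label{ss:pairs}
In this section and the next, $Q$ is a poset and $\cL$ is an interval in its lattice of ideals. Thus $\cL$ consists of all ideals between two given ones, and is closed under unions and intersections. The terms \emph{up-set} and \emph{down-set} refer to subsets of $\cL$, ordered by inclusion.

Two nonnegative functions $(b,b')$ on the ideals of $Q$ form a \emph{right pair} if:

\smallskip
\begin{itemize}
\item[(R1)] $b'(I)=\sum_{J\gtrdot I}b(J)$ for all $I\in\cL$;
\item[(R2)] $b(K+m)\,b'(I)\le b(I+m)\,b'(K)$ for all $K\lessdot I$ in $\cL$ and all $K+m\gtrdot K$ other than $I$;
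\item[(R3)] $b(K)\,b'(I)\le b(I)\,b'(K)$ for all $K\lessdot I$ in $\cL$;
\item[(R4)] the supports of $b$ and $b'$ in $\cL$ are up-sets, and the first is contained in the second.
\end{itemize}
\smallskip

\noindent
Dually, two nonnegative functions $(a,a')$ form a \emph{left pair} if:

\smallskip
\begin{itemize}
\item[(L1)] $a'(I)=\sum_{K\lessdot I}a(K)$ for all $I\in\cL$;
\item[(L2)] $a(I-m)\,a'(K)\le a(K-m)\,a'(I)$ for all $K\lessdot I$ in $\cL$ and all $I-m\lessdot I$ other than $K$;
\item[(L3)] $a(I)\,a'(K)\le a(K)\,a'(I)$ for all $K\lessdot I$ in $\cL$;
\item[(L4)] the supports of $a$ and $a'$ in $\cL$ are down-sets, and the first is contained in the second.
\end{itemize}
\smallskip

\noindent
The sums run over all ideals of $Q$, and the ideals $K+m$ and $I-m$ need not lie in~$\cL$.

For $I\in\cL$ with $b'(I)>0$, let $I^+$ be the random ideal that equals $J\gtrdot I$ with probability $b(J)/b'(I)$. For $I\in\cL$ with $a'(I)>0$, let $I^-$ equal $K\lessdot I$ with probability $a(K)/a'(I)$. Whenever these are defined for $K\lessdot I$ in $\cL$,
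\begin{equation}\label{eq:steps}
\text{there is a coupling with } K^+\lessdot I^+, \text{ and a coupling with } K^-\lessdot I^-.
\end{equation}
Indeed, by (R2) we can arrange that $I^+=I+m$ whenever $K^+=K+m\ne I$. In the remaining case we have $K^+=I\lessdot I^+$. The second claim is dual.

\subsection{Matrix scaling}
We need a version of Sinkhorn's scaling theorem~\cite{Sin}, and include the usual variational proof.

\begin{lemma}\label{l:scaling}
Consider a finite bipartite graph on $U\sqcup V$, with positive weights $\sigma$ on $U$ and $\delta$ on~$V$. Suppose that $\delta(D)<\sigma(\partial D)$ for every nonempty $D\subseteq V$, where $\partial D$ is the set of neighbors of~$D$. Then there are positive functions $\varphi$ on $U$ and $\psi$ on $V$ such that
\[
\varphi(u)\sum_{v\sim u}\psi(v)<\sigma(u)\ \text{ for all } u\in U,\qquad
\psi(v)\sum_{u\sim v}\varphi(u)=\delta(v)\ \text{ for all } v\in V.
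\]
\end{lemma}

\begin{proof}
For $t\in\mathbb R^V$, put $D_\tau:=\{v:t_v>\tau\}$. Then
\begin{align*}
\Psi(t)\ &:=\ \sum_u\sigma(u)\log\Big(1+\sum_{v\sim u}e^{t_v}\Big)-\sum_v\delta(v)\,t_v\\
&\ge\ \int_0^\infty\big(\sigma(\partial D_\tau)-\delta(D_\tau)\big)\,d\tau+\sum_v\delta(v)\max\{-t_v,0\}.
\end{align*}
The right side tends to infinity as $\|t\|\to\infty$, so $\Psi$ attains its minimum. At a minimum point, put $\psi(v):=e^{t_v}$ and $\varphi(u):=\sigma(u)/\big(1+\sum_{v\sim u}\psi(v)\big)$. The inequalities are then clear, and the equalities say that $\nabla\Psi=0$.
\end{proof}

\subsection{Minimum cuts}
Fix a left pair $(a,a')$, a right pair $(b,b')$, and $\lambda>0$. Put $Z:=ab$ and $Z':=ab'$. For $\cS\subseteq\cL$, let
\[
N(\cS)\ :=\ \{I\in\cL\,:\,K\sqsubseteq I\text{ for some }K\in\cS\}.
\]
Note that $N(\cS)=\cS$ when $\cS$ is an up-set. The next lemma is the key step of the proof.

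\begin{lemma}\label{l:cut}
The maximum of $Z'(\cS)-\lambda Z(N(\cS))$ over all $\cS\subseteq\cL$ is attained at an up-set.
\end{lemma}

\begin{proof}
Let $\cS$ be a maximizer that is minimal under inclusion. Then $Z'>0$ on~$\cS$. Define
\[
\cC:=\{I\in N(\cS)\setminus\cS\,:\,a(I)>0\},\qquad \cT:=\{J\in\cL\setminus N(\cS)\,:\,Z(J)>0\}.
\]
Let $\cA$ be the up-set generated by~$\cS$. Every ideal in $\cA\setminus\cS$ contains an ideal in $N(\cS)\setminus\cS$. If $\cC=\varnothing$, then (L4) shows that $a$ vanishes on $\cA\setminus\cS$, and so $\cA$ is also a maximizer. We assume that $\cC\ne\varnothing$ and derive a contradiction.

By (R4), we have $Z'>0$ on~$\cC$. We also have:
\begin{equation}\label{eq:midpoint}
\text{if } K\lessdot M\lessdot J \text{ with } K\in\cS \text{ and } J\in\cT,\ \text{ then } M\in\cC.
\end{equation}
Indeed, $M$ lies in $\cL$, and hence in $N(\cS)$. It is not in $\cS$ since $J\notin N(\cS)$, and $a(M)>0$ by (L4).

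\smallskip\noindent\textbf{Step 1: two scalings.}
Let $\cD\subseteq\cC$ be nonempty. Let $\partial^-\cD$ be the set of ideals in $\cS$ covered by a member of $\cD$, and let $\partial^+\cD$ be the set of ideals in $\cT$ that cover a member of~$\cD$. Removing the nonempty set $\partial^-\cD$ from $\cS$ removes all of $\cD$ from $N(\cS)$, and strictly decreases the objective. Adding $\cD$ to $\cS$ does not increase the objective. Therefore
\[
\lambda Z(\cD)<Z'(\partial^-\cD)\qquad\text{and}\qquad 0<Z'(\cD)\le\lambda Z(\partial^+\cD).
\]
Choose $\theta$ slightly larger than $\lambda$, so that for all nonempty $\cD\subseteq\cC$,
\[
\theta Z(\cD)<Z'(\partial^-\cD)\qquad\text{and}\qquad Z'(\cD)<\theta Z(\partial^+\cD).
\]

Apply Lemma~\ref{l:scaling} to the cover relation between $U=\cS$ and $V=\{I\in\cC:b(I)>0\}$, with $\sigma=Z'$ and $\delta=\theta Z$. Write $\varphi=a\alpha$ and $\psi=b\beta$. We obtain
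\begin{equation}\label{eq:lower}
\alpha(K)\,\E\beta(K^+)<1\quad(K\in\cS),\qquad\quad
\beta(I)\,\E\alpha(I^-)=\theta\,\frac{a(I)}{a'(I)}\quad(I\in\cC).
\end{equation}
Here $\E\alpha(I^-)>0$ for all $I\in\cC$, and when $b(I)=0$ we use the equality to define~$\beta(I)$. These extra values do not affect $\E\beta(K^+)$. Thus $\alpha$ is positive on $\cS$ and $\beta$ is positive on $\cC$. Both are taken to be zero on all other ideals of~$Q$.

Next, apply Lemma~\ref{l:scaling} to $U=\cT$ and $V=\cC$, with $\sigma=\theta Z$ and $\delta=Z'$. This time write $\varphi=b\widetilde\beta$ and $\psi=a\widetilde\alpha$. Then $\widetilde\alpha$ is positive on $\cC$ and $\widetilde\beta$ is positive on~$\cT$. Extending both by zero, we obtain
\begin{equation}\label{eq:upper}
\widetilde\alpha(I)\,\E\widetilde\beta(I^+)=1\quad(I\in\cC),\qquad\quad
\widetilde\beta(J)\,\E\widetilde\alpha(J^-)<\theta\,\frac{a(J)}{a'(J)}\quad(J\in\cT).
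\end{equation}

\smallskip\noindent\textbf{Step 2: a maximum principle.}
Since $\partial^+\cC\neq\varnothing$, we can define
\[
\Gamma\ :=\ \max\big\{\widetilde\beta(J)/\beta(I)\ :\ I\in\cC,\ J\in\cT,\ I\lessdot J\big\}\ >\ 0.
\]
Let $K\in\cS$ and $M\in\cC$ satisfy $K\lessdot M$, and couple $K^+\lessdot M^+$ by \eqref{eq:steps}. If $M^+\in\cT$, then $K^+\in\cC$ by \eqref{eq:midpoint}. Hence $\widetilde\beta(M^+)\le\Gamma\beta(K^+)$ in all cases. Taking expectations, and using the first relations in \eqref{eq:lower} and \eqref{eq:upper}, we get
\begin{equation}\label{eq:alpha}
\alpha(K)\ \le\ \Gamma\,\widetilde\alpha(M).
\end{equation}

Now let $I\lessdot J$ attain the maximum $\Gamma$, and couple $I^-\lessdot J^-$. If $I^-\in\cS$, then $J^-\in\cC$ by \eqref{eq:midpoint}. So \eqref{eq:alpha} gives $\E\alpha(I^-)\le\Gamma\,\E\widetilde\alpha(J^-)$. The second relations in \eqref{eq:lower} and \eqref{eq:upper} now give
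\[
\theta\,\frac{a(I)}{a'(I)}\ =\ \beta(I)\,\E\alpha(I^-)\ \le\ \widetilde\beta(J)\,\E\widetilde\alpha(J^-)\ <\ \theta\,\frac{a(J)}{a'(J)}\,.
\]
This contradicts (L3).
\end{proof}

We call an up-set $\cA$ \emph{$\lambda$-optimal} for $(Z,Z')$ if it maximizes $Z'(\cA)-\lambda Z(\cA)$ among all up-sets, including the empty one.

\begin{cor}\label{c:flow}
Let $\cA$ be $\lambda$-optimal for $(Z,Z')$. Then there is a nonnegative function $\pi$ on the pairs $K\sqsubseteq I$ in $\cL$ such that:
\begin{itemize}
\item[\textup{(a)}] $\sum_I\pi(K,I)\le Z'(K)$ for all $K$, with equality if $K\notin\cA$;
\item[\textup{(b)}] $\sum_K\pi(K,I)\le\lambda Z(I)$ for all $I$, with equality if $I\in\cA$;
\item[\textup{(c)}] if $\pi(K,I)>0$, then $K$ and $I$ are both in $\cA$ or both outside~$\cA$.
\end{itemize}
\end{cor}

\begin{proof}
Form a network with a source, a sink, and two copies of~$\cL$. Join the source to each $K$ in the first copy with capacity $Z'(K)$. Join each $I$ in the second copy to the sink with capacity $\lambda Z(I)$. Whenever $K\sqsubseteq I$, join $K$ in the first copy to $I$ in the second with infinite capacity. The least capacity of a cut whose source side meets the first copy in $\cS$ is $Z'(\cL\setminus\cS)+\lambda Z(N(\cS))$. By Lemma~\ref{l:cut}, the source together with the two copies of $\cA$ is a minimum cut. By the max-flow min-cut theorem, a maximum flow $\pi$ saturates all edges that leave this set and vanishes on all edges that enter it. This gives (a)--(c).
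\end{proof}

\section{Cross product inequalities via flows}\label{s:cross}

\subsection{Comparing two cuts}\label{ss:compare}
Let $(a_0,a_1)$ and $(a_1,a_2)$ be left pairs, and let $(b_0,b_1)$ be a right pair. For $i,j\in\{0,1\}$, put $Z_{ij}:=a_ib_j$. Corollary~\ref{c:flow} applies both to $(Z_{00},Z_{01})$ and to $(Z_{10},Z_{11})$.

\begin{lemma}\label{l:compare}
Let $0<\lambda_0<\lambda_1$, and let $\cA_i$ be $\lambda_i$-optimal for $(Z_{i0},Z_{i1})$, where $i=0,1$. Suppose that $I\in\cL$ satisfies $Z_{01}(I)>0$, and that $I\sqsubseteq J$ for some $J\in\cA_1$. Then $I\in\cA_0$.
\end{lemma}

\begin{proof}
Let $\pi_0$ and $\pi_1$ be the two flows given by Corollary~\ref{c:flow}. Put
\[
\cB:=\cL\setminus\cA_0\qquad\text{and}\qquad\cB_j:=\{I\in\cB\,:\,Z_{0j}(I)>0\}.
\]
Then $\cB$ is a down-set, and $\cB_0\subseteq\cB_1$ by (R4). We must show that no ideal in $\cA_1$ equals or covers an ideal in~$\cB_1$.

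\smallskip\noindent\textbf{Step 1: equal ideals.}
Let $\cD:=\{I\in\cB\cap\cA_1:a_0(I)>0\}$, and put $f:=a_1/a_0$ on~$\cD$. If $K\in\cD$ and $\pi_0(K,I)>0$, then $I\in\cD$, and $f(K)\le f(I)$ by (L3). Hence
\[
Z_{11}(\cD)\ =\ \sum_{K\in\cD}f(K)\,Z_{01}(K)\ \le\ \lambda_0\sum_{I\in\cD}f(I)\,Z_{00}(I)\ =\ \lambda_0\,Z_{10}(\cD).
\]
If $J\in\cD$ and $\pi_1(M,J)>0$, then $M\in\cA_1$ and $M\subseteq J$, so $M\in\cD$ by (L4). Hence $\lambda_1Z_{10}(\cD)\le Z_{11}(\cD)$. Since $\lambda_0<\lambda_1$, we conclude that $Z_{11}(\cD)=0$. As $f>0$ by (L4), this means that $\cB_1\cap\cA_1=\varnothing$.

\smallskip\noindent\textbf{Step 2: covers.}
For $j=0,1$, let
\[
E_j\ :=\ \sum_{I\in\cB_j}\ \sum_{J\in\cA_1,\ J\gtrdot I}a_0(I)\,b_j(J).
\]
All terms are positive by (R4), so it remains to show that $E_1=0$. This follows from the inequalities $\lambda_1E_0\le E_1\le\lambda_0E_0$, which we now prove.

For the upper bound, write
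\[
E_j=\sum_{I\in\cB_j}Z_{0j}(I)\,p_j(I),\qquad\text{where}\quad p_j(I):=\sum_{J\in\cA_1,\ J\gtrdot I}\frac{b_j(J)}{b_j(I)}\,.
\]
Suppose that $K\in\cB_1$ and $\pi_0(K,I)>0$. Then $I\in\cB_0$, so $I\notin\cA_1$ by Step~1. If $K+u\in\cA_1$ covers $K$, it follows that $u\notin I$ and $I+u\in\cA_1$. Moreover,
\[
\frac{b_1(K+u)}{b_1(K)}\ \le\ \frac{b_0(I+u)}{b_0(I)}\,,
\]
by (R3) if $K=I$, and by (R2) if $K\lessdot I$. Thus $p_1(K)\le p_0(I)$. Summing against $\pi_0$ gives $E_1\le\lambda_0E_0$.

For the lower bound, write
\[
E_j=\sum_{J\in\cA_1}Z_{1j}(J)\,q_j(J),\qquad\text{where}\quad q_j(J):=\sum_{I\in\cB_j,\ I\lessdot J}\frac{a_0(I)}{a_1(J)}\,.
\]
When $a_1(J)=0$, the last sum is empty by (L1). Suppose that $J\in\cA_1$ and $\pi_1(M,J)>0$. Then $M\in\cA_1$, and $a_1(M),a_1(J)>0$. We claim that $q_0(J)\le q_1(M)$. If $M=J$, this follows from $\cB_0\subseteq\cB_1$.

Now let $M\lessdot J$, and let $J-u\in\cB_0$ be covered by~$J$. By Step~1 we have $J-u\ne M$, so $u\in M$. The ideal $M-u=M\cap(J-u)$ lies in $\cL$, and hence in~$\cB$. It satisfies $a_0(M-u)>0$ by (L4), and $b_1(M-u)\ge b_0(J-u)>0$ by (R1). Thus $M-u\in\cB_1$. Finally, (L2) gives
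\[
\frac{a_0(J-u)}{a_1(J)}\ \le\ \frac{a_0(M-u)}{a_1(M)}\,,
\]
which proves the claim. Summing against $\pi_1$ gives $\lambda_1E_0\le E_1$.
\end{proof}

\subsection{A covering coupling}
We first apply Lemma~\ref{l:compare} when the two networks coincide.

\begin{prop}\label{p:cover}
Let $(a,a)$ be a left pair with $a>0$ on $\cL$, and let $(b,b')$ be a right pair with $b(\cL)>0$. Let $K_0$ and $K_1$ be random elements of $\cL$ with laws proportional to $ab$ and $ab'$, respectively. Then they can be coupled so that $K_1\sqsubseteq K_0$.
\end{prop}

\begin{proof}
Put $Z:=ab$, $Z':=ab'$ and $\rho:=Z'(\cL)/Z(\cL)$. By (R4), we have $\rho>0$. We claim that the empty set is $\rho$-optimal.

Suppose not. Then the maximum of $Z'-\lambda Z$ over up-sets is positive for all $\lambda$ in some interval $(\rho,\rho+\varepsilon)$. There are finitely many up-sets, so one of them, say $\cA$, is optimal for two values $\lambda_0<\lambda_1$ in this interval. It is nonempty, so it contains the greatest element of~$\cL$. Apply Lemma~\ref{l:compare} with $a_0=a_1=a_2=a$ and $\cA_0=\cA_1=\cA$. Since the support of $Z'$ is an up-set, downward induction shows that $\cA$ contains this support, and hence also the support of~$Z$. But then
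\[
Z'(\cA)-\lambda_0Z(\cA)\ =\ (\rho-\lambda_0)\,Z(\cL)\ <\ 0,
\]
a contradiction.

Now use Corollary~\ref{c:flow} with $\lambda=\rho$ and $\cA=\varnothing$. The first marginal of $\pi$ is $Z'$, and the second is at most~$\rho Z$. The total masses agree, so the second marginal equals~$\rho Z$. Normalizing $\pi$ gives the coupling.
\end{proof}

\subsection{From couplings to cross products}
Return to the setting of \S\ref{ss:compare}, and put $F_{ij}:=Z_{ij}(\cL)$. Assume that $F_{00}>0$. By (L4) and (R4), all four numbers $F_{ij}$ are then positive. Let $\mu_{ij}:=Z_{ij}/F_{ij}$ be the corresponding probability measures on~$\cL$.

\begin{prop}\label{p:cross}
Suppose that for each $j\in\{0,1\}$ there is a coupling of $I\sim\mu_{0j}$ and $J\sim\mu_{1j}$ with $|J\setminus I|\le1$. Then $F_{10}\,F_{01}\ge F_{00}\,F_{11}$.
\end{prop}

\begin{proof}
For $i=0,1$ and $\lambda\ge0$, let
\[
W_i(\lambda)\ :=\ \min_{\cA}\,\big(Z_{i1}(\cL\setminus\cA)+\lambda\,Z_{i0}(\cA)\big),
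\]
where $\cA$ runs over all up-sets. The function $W_i$ is continuous, piecewise linear and bounded, with $W_i(0)=0$. For $\lambda>0$, the minimizers are exactly the $\lambda$-optimal up-sets for $(Z_{i0},Z_{i1})$. Choose one, and call it $\cA_i(\lambda)$. Away from the finitely many breakpoints,
\[
\frac{d}{d\lambda}\,W_i(\lambda)=Z_{i0}\big(\cA_i(\lambda)\big)\qquad\text{and}\qquad
-\frac{d}{d\lambda}\,\frac{W_i(\lambda)}{\lambda}=\frac{Z_{i1}\big(\cL\setminus\cA_i(\lambda)\big)}{\lambda^2}\,.
\]
Integrating over $(0,1)$ and $(1,\infty)$, respectively, we get
\begin{equation}\label{eq:W}
\frac{W_i(1)}{F_{i0}}=\int_0^1\mu_{i0}\big(\cA_i(\lambda)\big)\,d\lambda,\qquad
\frac{W_i(1)}{F_{i1}}=\int_1^\infty\frac{1-\mu_{i1}\big(\cA_i(\lambda)\big)}{\lambda^2}\,d\lambda.
\end{equation}

Suppose that $\lambda>0$ is not a breakpoint of~$W_0$. Then $\cA_0(\lambda)$ is also optimal for a slightly smaller parameter, so Lemma~\ref{l:compare} applies to $\cA_0(\lambda)$ and $\cA_1(\lambda)$. Sample $(I,J)$ from one of the two couplings. For either value of $j$, we have $Z_{01}(I)>0$ by (R4). If $J\in\cA_1(\lambda)$, then $I\sqsubseteq I\cup J\in\cA_1(\lambda)$, and the lemma gives $I\in\cA_0(\lambda)$. Therefore
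\[
\mu_{1j}\big(\cA_1(\lambda)\big)\ \le\ \mu_{0j}\big(\cA_0(\lambda)\big)\qquad\text{for } j=0,1.
\]
By \eqref{eq:W}, it follows that $W_1(1)/F_{10}\le W_0(1)/F_{00}$ and $W_1(1)/F_{11}\ge W_0(1)/F_{01}$. Note also that $W_0(1)\ge\sum_{I\in\cL}\min\{Z_{00}(I),Z_{01}(I)\}>0$ by (R4). We conclude that
\[
\frac{F_{11}}{F_{01}}\ \le\ \frac{W_1(1)}{W_0(1)}\ \le\ \frac{F_{10}}{F_{00}}\,.\qedhere
\]
\end{proof}

\section{Proof of the main theorem}\label{s:proof}

\subsection{Padded posets}
Conditions (L4) and (R4) need not hold for an arbitrary poset, so we first treat a special class. We call $(P,x,y,z)$ \emph{$\nu$-padded} if $x\prec y\prec z$, the element $x$ is not minimal, and $X\setminus\{x,y,z\}$ contains
\begin{itemize}
\item $\nu$ maximal elements of $P$ whose only lower cover is $x$,
\item $\nu$ maximal elements of $P$ whose only lower cover is $y$, and
\item $\nu$ minimal elements of $P$ whose only upper cover is $y$.
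\end{itemize}
Until \S\ref{ss:together}, we assume that $P$ is $\nu$-padded with $\nu\ge k+\ell+3$, and that $\F(k,\ell)>0$.

For $w\in\{x,y\}$, let $\cL_w$ be the set of ideals of $P-w$ that contain all elements below $w$ and no element above~$w$. It is an interval in the lattice of ideals of $P-w$. A linear extension of $P$ is the same as a choice of the set $I\in\cL_w$ of elements preceding $w$, a linear extension of $I$, and a linear extension of $(P-w)\setminus I$.

Take $Q=P-y$ and $\cL=\cL_y$. Let $a_i(I)$ be the number of linear extensions of $I$ in which $x$ is in position $k+i$ counted from the end. Let $b_j(I)$ be the number of linear extensions of $Q\setminus I$ in which $z$ is in position $\ell+j$. These numbers are zero if $x\notin I$ and if $z\in I$, respectively. Then
\begin{equation}\label{eq:split}
\F(k+i,\ell+j)\ =\ \sum_{I\in\cL_y}a_i(I)\,b_j(I).
\end{equation}

In the notation of \S\ref{ss:h}, we have $b_j=h_{\ell+j}$, with $z$ as the only marked element. Thus $(b_0,b_1)$ satisfies (R1)--(R3) by \eqref{eq:h1}--\eqref{eq:h3}. For $I\in\cL_y$, the padding elements of the second kind are isolated in $Q\setminus I$, so (R4) follows from Lemma~\ref{l:support}. The same argument in the dual poset, with $x$ marked and with the padding elements of the third kind, shows that $(a_0,a_1)$ and $(a_1,a_2)$ are left pairs.

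We are therefore in the setting of Section~\ref{s:cross}. In particular, $F_{ij}=\F(k+i,\ell+j)>0$ for $i,j\in\{0,1\}$. The measure $\mu_{ij}$ is the law of the set of elements preceding $y$ in a uniformly random member of $\cF(k+i,\ell+j)$.

\subsection{Constructing the coupling}

\begin{lemma}\label{l:coupling}
For each $j\in\{0,1\}$, there is a coupling of $I\sim\mu_{0j}$ and $J\sim\mu_{1j}$ with $|J\setminus I|\le1$.
\end{lemma}

\begin{proof}
We now split at $x$, so take $Q=P-x$ and $\cL=\cL_x$. Let $h_1,h_2,\ldots$ be the functions of \S\ref{ss:h} for the marked elements $z_1=y$ and $z_2=z$, with $c_2=\ell+j$. For $K\in\cL_x$, the padding elements of the first kind are isolated in $Q\setminus K$, and there are more than $k+1+c_2$ of them. As above, it follows that $(h_k,h_{k+1})$ is a right pair.

Let $e(K)$ be the number of linear extensions of~$K$. Then $(e,e)$ is a left pair. Indeed, $e$ is positive, and (L1)--(L3) are \eqref{eq:h1}--\eqref{eq:h3} for the dual poset with no marked elements. For (L1) we use that $\varnothing\notin\cL_x$, since $x$ is not minimal.

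For $i=0,1$, let $K_i$ be the set of elements preceding $x$ in a uniformly random member of $\cF(k+i,\ell+j)$. Its law is proportional to $e\,h_{k+i}$. By Proposition~\ref{p:cover}, we can couple these sets so that $K_1\sqsubseteq K_0$. Sample the element $m$ that immediately follows $x$ in the second extension, from its conditional law given~$K_1$. Put
\[
H_0:=K_0,\qquad H_1:=K_1+m,\qquad M:=H_0\cup H_1=K_0\cup\{m\}.
\]
Then $H_0\sqsubseteq M$ and $H_1\sqsubseteq M$. Both $h_k(H_0)$ and $h_k(H_1)$ are positive. In particular $m$ is unmarked, so $h_k(M)>0$ by Lemma~\ref{l:support}.

For an ideal $H$ with $h_k(H)>0$, choose uniformly one of the extensions counted by $h_k(H)$. Let $\widehat H$ be the union of $H$ and the first $k-1$ elements of this extension. Thus $\widehat H$ is obtained from $H$ in $k-1$ random steps, indexed by $t=k-1,\dots,1$. Step $t$ moves from an ideal $U$ to $V\gtrdot U$ with probability $h_t(V)/h_{t+1}(U)$. By \eqref{eq:h2}, two copies of a step can be coupled so as to preserve the relation $\sqsubseteq$, exactly as in \eqref{eq:steps}.

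Hence, given $(H_0,H_1)$, there is a coupling with $\widehat H_0\sqsubseteq\widehat M$ and a coupling with $\widehat H_1\sqsubseteq\widehat M$. We combine them by sampling $\widehat M$ first. The sets $I:=\widehat H_0+x$ and $J:=\widehat H_1+x$ have laws $\mu_{0j}$ and $\mu_{1j}$, and
\[
|J\setminus I|\ \le\ |\widehat M\setminus\widehat H_0|\ \le\ 1.\qedhere
\]
\end{proof}

Combining \eqref{eq:split}, Lemma~\ref{l:coupling} and Proposition~\ref{p:cross}, we obtain the following.

\begin{cor}\label{c:padded}
Let $P$ be $\nu$-padded with $\nu\ge k+\ell+3$, and suppose that $\F(k,\ell)>0$. Then all four counts in \eqref{eq:CPC} are positive, and \eqref{eq:CPC} holds. \qed
\end{cor}

\subsection{Putting everything together}\label{ss:together}

\begin{proof}[Proof of Theorems~\ref{t:main} and~\ref{t:general}]
It is enough to prove \eqref{eq:general} for $k<p$ and $\ell<q$. Put $\nu:=p+q+1$.

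Suppose first that $P$ is $\nu$-padded. If $\F(k,\ell)=0$, there is nothing to prove. Otherwise, repeated use of Corollary~\ref{c:padded} shows that $\F$ is positive on the rectangle $[k,p]\times[\ell,q]$, and that \eqref{eq:CPC} holds on each of its unit squares. Multiplying these inequalities and cancelling gives \eqref{eq:general}.

Now let $P$ be arbitrary. We may assume that some linear extension lists $x,y,z$ in this order. We can then add the relations $x\prec y\prec z$ without changing~$\F$. Place a chain of $N\ge1$ new elements below $P$, and another chain of $N$ new elements above~$P$. Then add $\nu$ maximal elements covering only $x$, another $\nu$ maximal elements covering only $y$, and $\nu$ minimal elements covered only by~$y$. The resulting poset $P_N$ is $\nu$-padded. Denote its counts by~$\F_N$.

A linear extension of $P$ extends uniquely to the two chains. Insert the $3\nu$ padding elements one at a time. Each has $N+O(1)$ available places, and only $O(1)$ of these lie between $x$ and~$z$. An insertion at any other place leaves both gaps unchanged. Therefore, for all fixed $k',\ell'\ge1$,
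\[
\F_N(k',\ell')\ =\ N^{3\nu}\,\F(k',\ell')+O\big(N^{3\nu-1}\big)\qquad\text{as } N\to\infty.
\]
Apply \eqref{eq:general} to $P_N$, divide by $N^{6\nu}$, and let $N\to\infty$. This proves \eqref{eq:general} for~$P$.
\end{proof}

\section{Final remarks}\label{s:finrem}

\subsection{}
With no marked elements, \eqref{eq:h2} is a known consequence of Fishburn's inequality \cite{Fis}, see \cite[\S8]{BL}. Virtanen \cite{Vir} used this monotonicity to couple two Markov chains on ideals. He obtained an inclusion coupling of the sets preceding one element at two consecutive positions. That paper is the closest precursor of our approach, and it suggested the use of inclusion couplings here. Lemma~\ref{l:shift} is also proved by coupling two chains, and Proposition~\ref{p:cover} gives an analogue of his coupling when gaps are prescribed instead of a position. The relation $\sqsubseteq$ is the one in the \emph{stochastic covering property} of Pemantle and Peres~\cite{PP}, see also~\cite{FM}.

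\subsection{}
Bounds on Sinkhorn potentials have been used to prove Caffarelli's contraction theorem \cite{FGP,ChP}. The maximum principle in Lemma~\ref{l:cut} is a discrete argument in the same spirit.

\subsection{}
By \cite[\S3]{CPP1}, the Kahn--Saks inequality \cite{KS} follows from \eqref{eq:CPC}. Theorem~\ref{t:main} thus gives a proof of it that avoids the Alexandrov--Fenchel inequality.

\subsection{}
Our proof passes to a limit several times. It does not give an injection, and it does not determine when \eqref{eq:CPC} is an equality. We leave both questions open.

\end{document}
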